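\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\best}{top}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Tight quantitative Gibbard--Satterthwaite theorem, with applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By the Gibbard--Satterthwaite theorem, a voting rule that can never be manipulated is a dictator or has at most two possible winners. Mossel and R\'acz proved that if a rule on $n$ voters and $k$ alternatives is $\epsilon$-far from the nonmanipulable rules, then a random profile is manipulable with probability at least $\epsilon^{15}/(n^{67}k^{O(1)})$, and they asked for the tight bound. We show that it is $\epsilon^2\sqrt{\log(1/\epsilon)/n}$, up to a factor polynomial in $k$.

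As an application, we show that the total manipulation power of the voters is at least $\epsilon^2\log(1/\epsilon)/k^{O(1)}$, whatever their number. This bound is tight in the same sense.
\end{abstract}

\section{Introduction}

The Gibbard--Satterthwaite theorem~\cite{Gib73,Sat75} is the central impossibility result on strategic voting. Each of $n$ voters ranks $k\ge3$ alternatives, and a \emph{rule} $f$ assigns a winner to the resulting \emph{profile} $\sigma=(\sigma_1,\dots,\sigma_n)$. Voter $i$ can \emph{manipulate} at $\sigma$ if reporting some other ranking leads to a winner that $\sigma_i$ prefers to $f(\sigma)$. According to the theorem, the nonmanipulable rules are of two kinds:
\begin{enumerate}
\item \emph{Dictators}: the winner is $\best_H(\sigma_i)$, the favourite of a fixed voter $i$ in a fixed set $H$ of alternatives.
\item \emph{Duels}: the winner is one of two fixed alternatives $a,b$, and the event that $a$ wins is an increasing function of the set of voters who prefer $a$ to $b$.
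\end{enumerate}
Call $f$ \emph{$\epsilon$-far} if it disagrees with each of these rules on at least an $\epsilon$ fraction of the profiles. A quantitative version of the theorem bounds from below the probability that an $\epsilon$-far rule is manipulable at a uniformly random profile.

Friedgut, Kalai, Keller and Nisan~\cite{FKKN11} proved the first such bounds, for $k=3$: of order $\epsilon^6/n$ in general, and of order $\epsilon^2/n$ for neutral rules, which are rules symmetric in the alternatives. Isaksson, Kindler and Mossel~\cite{IKM12} obtained $\epsilon^2/(n^3k^{O(1)})$ for neutral rules with $k\ge4$. (These two papers measure the distance $\epsilon$ to slightly different families.) Mossel and R\'acz~\cite{MR15} removed the neutrality assumption, with the bound $\epsilon^{15}/(10^{39}n^{67}k^{166})$. They posed the problem of finding the tight bounds, both for the probability of manipulation and for the expected number of voters who can manipulate.

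Here we find both bounds, up to a factor polynomial in $k$. Only the simplest misreports are needed. Say that a voter can \emph{swap-manipulate} if she can manipulate by exchanging two adjacent alternatives in her ranking, and let $N(\sigma)$ be the number of voters who can swap-manipulate at $\sigma$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following properties. Let $k\ge3$, $n\ge1$ and $0<\epsilon\le1/2$.

Every $\epsilon$-far rule satisfies $\E[N^r]\ge k^{-C}\epsilon^2\log^r(1/\epsilon)$ for all $r\in[1/2,1]$. In particular, since $N\le n$,
\[
 \Pr[N>0]\ge k^{-C}\epsilon^2\sqrt{\frac{\log(1/\epsilon)}{n}}
 \qquad\text{and}\qquad
 \E[N]\ge k^{-C}\epsilon^2\log(1/\epsilon).
\]

Conversely, suppose that $\epsilon\le1/100$ and $n\ge C\log(1/\epsilon)$, and allow arbitrary misreports. Then some $\epsilon$-far rule is manipulable with probability at most $C\epsilon^2\sqrt{\log(1/\epsilon)/n}$, and for some $\epsilon$-far rule the expected number of voters who can manipulate is at most $C\epsilon^2\log(1/\epsilon)$.
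\end{theorem}

(We do not determine the best power of $k$.)

The proof adapts the method by which Filmus~\cite{Fil20} extended the Friedgut--Kalai--Naor (FKN) theorem~\cite{FKN02} to the multislice. He uses the fact that a swap changes a Boolean function by $0$ or $\pm1$ to isolate a dictatorial coordinate. He then cuts the domain into pieces on which fewer colours move, applies a known theorem on each piece, and shows that the answers agree. For us the colours are the alternatives. We descend to two colours in a single step, which keeps the loss polynomial in $k$, and our two-colour theorem is the directed isoperimetric inequality of Khot, Minzer and Safra~\cite{KMS18}. The use of FKN-type theorems in social choice goes back to Kalai~\cite{Kal02}.

\subsection{Application to random misreports}

The \emph{manipulation power} $M_i(f)$ of voter $i$ is the probability that, at a random profile, she gains by reporting an independent, uniformly random ranking. The result of~\cite{FKKN11} quoted above comes from the inequality $\sum_iM_i(f)=\Omega(\epsilon^6)$ for $k=3$, which does not involve $n$. The bounds of~\cite{IKM12,MR15} for larger $k$ decay polynomially in $n$. Theorem~\ref{thm:main} removes this decay, and gives the correct dependence on $\epsilon$:
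\[
 \sum_{i=1}^nM_i(f)\ge k^{-O(1)}\epsilon^2\log(1/\epsilon).
\]

\subsection*{Preliminaries}
Profiles and points of Boolean cubes are uniformly distributed, and $\|\cdot\|$ is the corresponding $L^2$ norm. Logarithms are natural, and ``increasing'' is meant in the weak sense. The notation $O(\cdot)$ hides absolute constants. We write $A\lesssim B$ if $A\le k^{O(1)}B$, and $\Phi\approx_\gamma\Psi$ if $\|\Phi-\Psi\|^2\lesssim\gamma$.

Let $F_a$ be the indicator of the event $f=a$. Let $x_i^{ab}$ be the indicator that voter $i$ prefers $a$ to $b$, and let $x^{ab}=(x_i^{ab})_{i\in[n]}$.

Every function of the profile has an orthogonal (Hoeffding) decomposition $\Phi=\sum_{S\subseteq[n]}\Phi^S$, in which $\Phi^S$ depends only on the voters in $S$ and has mean zero in each of them.

\section{Functions of rankings}

This section collects the tools used in the proof.

\subsection{Swaps}

Let $e=\{a,b\}$ be a pair of alternatives. The involution $s_{i,e}$ exchanges $a$ and $b$ in $\sigma_i$ if they are adjacent there, and otherwise does nothing. Define the orthogonal projections
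\[
 E_{i,e}\Phi=\tfrac12(\Phi+\Phi\circ s_{i,e}),\qquad D_{i,e}=1-E_{i,e},\qquad E_e=\prod_{i=1}^nE_{i,e}.
\]
They all commute with the maps $\Phi\mapsto\Phi^S$. When there is a single voter we omit the index $i$.

An \emph{$e$-cube} is an orbit of the group generated by $s_{1,e},\dots,s_{n,e}$, so that $E_e$ averages over $e$-cubes. If $I$ is the set of voters who rank $a$ and $b$ adjacently, then the coordinates $(x_i^{ab})_{i\in I}$ identify the $e$-cube with $\{0,1\}^I$. All other comparisons are constant on it. For a random profile, $I$ contains each voter independently with probability $2/k$, and $x^{ab}$ is uniform given $I$.

\begin{lemma}\label{lem:swap}
Let $\sigma'=s_{i,e}\sigma$, and suppose that voter $i$ can swap-manipulate neither at $\sigma$ nor at $\sigma'$. If $a\notin e$ then $F_a(\sigma)=F_a(\sigma')$. If $a\in e$ is higher in $\sigma_i$ than in $\sigma'_i$ then $F_a(\sigma)\ge F_a(\sigma')$.
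\end{lemma}
\begin{proof}
Suppose that $f(\sigma)\ne f(\sigma')$. Of these two winners, $\sigma_i$ prefers $f(\sigma)$ and $\sigma'_i$ prefers $f(\sigma')$. The two rankings disagree only on $e$. Hence $e=\{f(\sigma),f(\sigma')\}$, with $f(\sigma)$ the higher one in $\sigma_i$.
\end{proof}

\subsection{Paths}

We connect rankings by sorting paths, as in~\cite{IKM12}.

\begin{lemma}\label{lem:paths}
Any two rankings $u,v$ are joined by a path $\Gamma(u,v)$ of at most $k^2$ rankings, each step of which swaps an adjacent pair on which $u$ and $v$ disagree. For independent uniform $u,v$, every ranking lies on $\Gamma(u,v)$ with probability at most $k^3/k!$.
\end{lemma}
\begin{proof}
Start at $u$, and in round $j$ raise the $j$th alternative of $v$ to position $j$. This swaps each pair on which $u,v$ disagree once, and no other pair. At the start of each of the $k$ rounds the current ranking is uniform. Every ranking visited during the round is obtained from it by moving the entry in one position to another, that is, by one of at most $k^2$ fixed bijections.
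\end{proof}

The paths yield a Poincar\'e inequality whose constant does not depend on $n$.

\begin{lemma}\label{lem:poincare}
Let $\mathcal G$ be the set of all pairs and $\Pi$ the expectation, or else let $\mathcal G$ be the set of all pairs other than $\{a,b\}$ and $\Pi$ the conditional expectation given $x^{ab}$. Then every $\Phi$ satisfies
\[
 \|\Phi-\Pi\Phi\|^2\lesssim\sum_{e\in\mathcal G}\|\Phi-E_e\Phi\|^2.
\]
\end{lemma}
\begin{proof}
Suppose first that $n=1$. Let $u,v$ be independent, and let $B$ be the event that they disagree only on pairs in $\mathcal G$. Then $\|\Phi-\Pi\Phi\|^2\le\E[(\Phi(u)-\Phi(v))^21_B]$. On $B$, the Cauchy--Schwarz inequality gives
\[
 (\Phi(u)-\Phi(v))^2\le k^2\sum_{w\in\Gamma(u,v)}\sum_{e\in\mathcal G}(\Phi(w)-\Phi(s_ew))^2,
\]
and the claim follows from Lemma~\ref{lem:paths}.

Still with one voter, list $\mathcal G$ as $e_1,\dots,e_m$ and let $T=E_{e_m}\cdots E_{e_1}$, so that $T\Pi=\Pi T=\Pi$. Given $\phi_0$ with $\Pi\phi_0=0$, put $\phi_j=E_{e_j}\phi_{j-1}$. Since $\phi_j$ is in the range of $E_{e_j}$, we have $\|\phi_0-E_{e_j}\phi_0\|\le\|\phi_0-\phi_j\|$. Therefore
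\[
 \|\phi_0\|^2\lesssim\sum_{j=1}^m\|\phi_j-\phi_{j-1}\|^2=\|\phi_0\|^2-\|T\phi_0\|^2.
\]
So $T$ is the identity on the range of $\Pi$, and has norm at most $1-1/K$ on its orthogonal complement, where $K\lesssim1$. The same then holds for $T^{\otimes n}$ and $\Pi^{\otimes n}$, with the same $K$. For $n$ voters this gives
\[
 \frac1K\|\Phi-\Pi\Phi\|\le\|\Phi-E_{e_m}\cdots E_{e_1}\Phi\|\le\sum_{e\in\mathcal G}\|\Phi-E_e\Phi\|.\qedhere
\]
\end{proof}

\subsection{Monotonicity}

A function is \emph{$a$-increasing} if it is an increasing function of the vectors $x^{ab}$, $b\ne a$, and \emph{$a$-decreasing} if its negative is $a$-increasing. Generate each ranking by sorting independent uniform scores of the alternatives. An $a$-increasing function increases with the scores of $a$ and decreases with all other scores. So by Harris's inequality~\cite{Har60}, two $a$-increasing functions have nonnegative covariance, and so do two $a$-decreasing functions. This stays true when the rankings of some voters are fixed.

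We say that $g$ has \emph{median zero} if $\Pr[g\ge0]$ and $\Pr[g\le0]$ are both at least $1/2$.

\begin{lemma}\label{lem:two}
Let $F$ be Boolean, and let $g,h$ be integer-valued and $a$-increasing, with median zero. Suppose that $\|F-z-g-h\|^2\le\gamma<1/20$ for some integer $z$. Then $\Var[g]\Var[h]=O(\gamma)$. If moreover $\E[F]\le1/5$, then $\|\min(g,0)\|^2\le2\gamma$.
\end{lemma}
\begin{proof}
By Harris's inequality, each of the events $g,h\ge0$ and $g,h\le0$ has probability at least $1/4$. Hence $z\in\{0,1\}$, and $z=1$ implies $\E[F]\ge1/4-\gamma>1/5$. The case $z=1$ reduces to the case $z=0$ on passing to $1-F,-g,-h$ and reversing the order, so assume that $z=0$.

Applying Harris's inequality three more times gives
\begin{align*}
 \gamma&\ge\E[\min(g,0)^21_{h\le0}]\ge\tfrac12\|\min(g,0)\|^2,\\
 \gamma&\ge\E[\max(g-1,0)^21_{h\ge0}]\ge\tfrac12\|\max(g-1,0)\|^2,\\
 \gamma&\ge\Pr[g\ge1,\ h\ge1]\ge\Pr[g\ge1]\Pr[h\ge1].
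\end{align*}
The first two lines imply $\|g\|^2\le2\Pr[g\ge1]+6\gamma$, and the same bound holds for $h$. Multiply these bounds and use the third line.
\end{proof}

For $g\colon\{0,1\}^n\to\R$ and $I\subseteq[n]$, let $d_I(g)$ be the $L^2$ distance from $g$ to the convex cone of functions that are increasing in every coordinate of $I$.

\begin{lemma}\label{lem:glue}
If $I,J$ are disjoint then $d_{I\cup J}(g)\le d_I(g)+d_J(g)$.
\end{lemma}
\begin{proof}
Let $P_I$ be the nearest-point map onto the cone. It does not increase distances, and it acts by the same map (isotonic regression) on each subcube obtained by fixing the coordinates outside $I$.

We recall why that map preserves order. Let $\phi\le\psi$ have images $\phi',\psi'$. The functions $\min(\phi',\psi')$ and $\max(\phi',\psi')$ are increasing, and substituting them for $\phi'$ and $\psi'$ does not increase $\|\phi-\phi'\|^2+\|\psi-\psi'\|^2$. By uniqueness of nearest points, $\phi'\le\psi'$.

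Consequently $P_IP_Jg$ is increasing in all coordinates of $I\cup J$, and
\[
 \|g-P_IP_Jg\|\le\|g-P_Ig\|+\|P_Ig-P_IP_Jg\|\le d_I(g)+d_J(g).\qedhere
\]
\end{proof}

\subsection{Two estimates on the Boolean cube}

The first estimate is an integer version of the FKN theorem.

\begin{lemma}\label{lem:fkn}
Let $\ell=c_0+\sum_{i=1}^mc_ix_i$ on $\{0,1\}^m$. If $\|\ell-\Phi\|^2=\gamma$ for some $\{0,\pm1\}$-valued $\Phi$, then $\sum_{i=1}^m\dist(c_i,\Z)^2=O(\gamma)$.
\end{lemma}
\begin{proof}
We have $\sum_{i\ge1}c_i^2=4\Var[\ell]\le8+8\gamma$, which suffices if $\gamma\ge1/100$. Otherwise, take logarithms in
\[
 1-2\pi^2\gamma\le\E[\cos2\pi\ell]\le\prod_{i=1}^m|\cos\pi c_i|\le\exp\Bigl(-\sum_{i=1}^m\dist(c_i,\Z)^2\Bigr).\qedhere
\]
\end{proof}

An \emph{$s$-random restriction} $\rho$ leaves each coordinate free independently with probability $s$, and fixes the others uniformly. The second estimate is a form of hypercontractivity for the erasure channel; see~\cite{NW16} for more precise results.

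\begin{lemma}\label{lem:hyper}
Let $A\colon\{0,1\}^n\to\{0,1\}$, let $s,t\in(0,1)$, and let $\lambda=st/(1+t)^2$. If $\rho$ is an $s$-random restriction and $Y=\E[A\mid\rho]$, then $\E[Y^{1+t}]\le\E[A]^{1+\lambda}$.
\end{lemma}
\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Let the two sections of $A$ along the last coordinate have means $(1\pm y)\E[A]$. Put $\alpha=(1+\lambda)/(1+t)<1$ and $B_\theta=\frac12((1+y)^\theta+(1-y)^\theta)$.

If the last coordinate is fixed, the induction hypothesis bounds the conditional expectation of $Y^{1+t}$ by $\E[A]^{1+\lambda}B_{1+\lambda}$. If it is free, the induction hypothesis and Minkowski's inequality give the bound $\E[A]^{1+\lambda}B_\alpha^{1+t}$. Since $B_\alpha\le1$, it is enough to show that $(1-s)B_{1+\lambda}+sB_\alpha\le1$.

Now $B_\theta=1+\sum_{j\ge1}\binom{\theta}{2j}y^{2j}$, and
\[
 \binom{1+\lambda}{2j}\le\frac{(1+\lambda)\lambda}{2j(2j-1)},\qquad\binom{\alpha}{2j}\le-\frac{\alpha(1-\alpha)}{2j(2j-1)}.
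\]
So we need $(1-s)(1+\lambda)\lambda\le s\alpha(1-\alpha)$. This is equivalent to $(1-s)t\le t-\lambda$, which holds since $\lambda\le st$.
\end{proof}

\section{Gibbard--Satterthwaite theorem}

We now prove the lower bound in Theorem~\ref{thm:main}. It rests on the following structure theorem, in which the error is linear.

\begin{theorem}\label{thm:structure}
Let $f$ be a rule, and let $\delta=\E[\sqrt N]$.
\begin{enumerate}
\item[(a)] If every alternative wins with probability at most $4/5$, then $\Pr[f\ne f']\lesssim\delta$ for some nonmanipulable rule $f'$.
\item[(b)] If $a$ wins with probability more than $4/5$, then for every $c\ne a$ there is an increasing Boolean function $A_c$ of $x^{ca}$ such that $\Pr[F_c\ne A_c]\lesssim\delta$.
\end{enumerate}
\end{theorem}

In deducing Theorem~\ref{thm:main}, the factor $\epsilon^2$ comes from Harris's inequality. The logarithm comes from random restrictions, which play a similar role in the proof of Talagrand's inequality~\cite{Tal93} by Eldan, Kindler, Lifshitz and Minzer~\cite{EKLM22}.

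\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Write $\mu(f)=\E[N^r]$, so that $\delta\le\mu(f)$. In case (a) we get $\epsilon\lesssim\mu(f)$, which is stronger than required.

In case (b), for an alternative $b\ne a$ put
\[
 p=\Pr[f=b],\qquad q=\Pr[f\notin\{a,b\}],\qquad\eta=\sum_{c\ne a}\Pr[F_c\ne A_c].
\]
Fix $1\le K\lesssim1$ such that $\eta\le K\mu(f)$ for all rules in case (b). The functions $A_b$ and $A'=\max_{c\ne a,b}A_c$ are $a$-decreasing, and $\E[A_bA']\le\eta$ because the events $f=c$ are disjoint. Hence
\begin{equation}\label{eq:harris}
 pq\le\E[A_b]\E[A']+2\eta\le3K\mu(f).
\end{equation}

For $L\ge3$, let $\kappa(L)$ be the largest number in $[0,1]$ such that $\mu(f)\ge\kappa(L)L^rpq$ whenever $p,q\le\exp(-L)$. Here $f$ ranges over all rules with $k$ alternatives and any number of voters, and $a,b$ over all distinct alternatives. By~\eqref{eq:harris}, $\kappa(L)\ge1/(3KL)$. Let $L_0$ be a sufficiently large fixed power of $k$. We claim that for $L\ge L_0$,
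\begin{equation}\label{eq:recursion}
 \kappa(L)\ge(1-9t)\kappa(L'),\qquad\text{where } t=L^{-1/8},\quad L'=(1-3t)\sqrt L-2\log L.
\end{equation}
Note that $(1-4t)\sqrt L\le L'\le\sqrt L$.

To prove the claim, let $p,q\le\exp(-L)$. We may assume that $\mu(f)<L^rpq$, and so $\eta\le KLpq$. Apply to the voters an $s$-random restriction $\rho$ with $s=L^{-1/2}$. Put
\[
 Y_c=\E[A_c\mid\rho],\qquad P=Y_b,\qquad Q=\sum_{c\ne a,b}Y_c,\qquad\omega=\exp(-(1-3t)\sqrt L).
\]
Since $\E[A_c]\le\exp(-L)+\eta\le\exp(1-L)$, Lemma~\ref{lem:hyper} gives
\[
 \E[Y_c1_{Y_c>\omega/k}]\le(k/\omega)^t\E[A_c]^{1+\lambda}\le\exp\bigl(t(1+\log k)-L^{1/4}\bigr)\E[A_c]\le t\E[A_c].
\]
Thus $\E[\min(P,\omega)]\ge(1-t)\E[P]$ and $\E[\min(Q,\omega)]\ge(1-t)\E[Q]$.

Given the set of free voters, $\min(P,\omega)$ and $\min(Q,\omega)$ are $a$-decreasing functions of the other voters. Their conditional means $U,V$ satisfy $U\le\E[P]$ and $V\le\E[Q]$, so that $UV\ge U\E[Q]+V\E[P]-\E[P]\E[Q]$. By Harris's inequality,
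\[
 \E[\min(P,\omega)\min(Q,\omega)]\ge\E[UV]\ge(1-2t)\E[P]\E[Q]\ge(1-3t)pq,
\]
where the last step uses $\E[P]\ge p(1-KLq)$ and $\E[Q]\ge q(1-KLp)$.

Let $p_\rho,q_\rho$ be the values of $p,q$ for the restricted rule $f_\rho$. We have $\E|P-p_\rho|+\E|Q-q_\rho|\le\eta$ and $\omega\eta\le tpq$. Therefore
\begin{equation}\label{eq:truncated}
 \E[\min(p_\rho,\omega)\min(q_\rho,\omega)]\ge(1-4t)pq.
\end{equation}
Harris's inequality for the free voters gives a bound in the other direction:
\[
 \E[p_\rho q_\rho]\le\E[PQ]+\eta\le\sum_{c\ne a,b}\E[A_bA_c]+\eta\le k\eta.
\]
Call $\rho$ \emph{good} if $p_\rho,q_\rho\le\omega L^2=\exp(-L')$. The remaining restrictions contribute at most $L^{-2}\E[p_\rho q_\rho]\le tpq$ to~\eqref{eq:truncated}. Hence $\E[p_\rho q_\rho1_{\rho\text{ good}}]\ge(1-5t)pq$.

Each voter counted by $N(\sigma)$ is free with probability $s$, so Jensen's inequality gives
\[
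 s^r\mu(f)\ge\E[\mu(f_\rho)]\ge\kappa(L')(L')^r(1-5t)pq.
\]
Since $L'/s\ge(1-4t)L$, this proves~\eqref{eq:recursion}.

Iterate~\eqref{eq:recursion} until the argument falls into $[3,L_0)$. The losses $9t$ add up to at most $9\sum_{j\ge0}L_0^{-2^j/8}\le1/2$. Thus $\kappa(L)\ge1/(6KL_0)$ for all $L\ge3$.

Return now to an $\epsilon$-far rule in case (b), and let $b$ be the second most likely winner. The duel that elects $b$ when $A_b=1$ and $a$ otherwise shows that $\epsilon\le q+\eta$. If $q<\epsilon/2$ then $\epsilon\lesssim\mu(f)$ and we are done. Otherwise, let $y=\max(p,q)$, so that $\epsilon/2\le q\le y\le1/5$ and $y\le kp$. Take $L=\log(1/y)$, or use~\eqref{eq:harris} if this is less than $3$. Since $y\log^r(1/y)$ is increasing on $(0,1/5]$,
\[
 \mu(f)\gtrsim pq\log^r(1/y)\ge\frac qk\,y\log^r(1/y)\ge\frac{\epsilon^2}{4k}\log^r(1/\epsilon).\qedhere
\]
\end{proof}

The rest of the section proves Theorem~\ref{thm:structure}. Its conclusions are trivial when $\delta\gtrsim1$, so we assume that $\delta\le k^{-C'}$ for a sufficiently large absolute constant $C'$.

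\subsection{Base case}

The base case describes $f$ on the $e$-cubes, where only two alternatives move. We use the robust directed Talagrand inequality. Khot, Minzer and Safra~\cite{KMS18} proved it up to a logarithmic factor, which was removed in~\cite{PRW22}. The form below is the Boolean case of the robust inequality in~\cite{BKR24}.

\begin{theorem}\label{thm:kms}
Let $\phi\colon\{0,1\}^m\to\{0,1\}$. Assign each edge along which $\phi$ decreases to one of its two endpoints, arbitrarily, and let $d(x)$ be the number of edges assigned to $x$. Then $\phi$ differs from some increasing Boolean function with probability $O(\E[\sqrt d])$.
\end{theorem}

\begin{lemma}\label{lem:base}
Let $e=\{a,b\}$. On average over the $e$-cube of a random profile, the restriction of $F_a$ differs from an increasing Boolean function of $x^{ab}$ with probability $O(\delta)$. If $c\notin e$ then $\|F_c-E_eF_c\|^2=O(\delta)$.
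\end{lemma}
\begin{proof}
Fix an $e$-cube $\mathcal Q$, and let $\delta_{\mathcal Q}$ be the mean of $\sqrt N$ on it. Let $\phi$ be one of $F_a,F_c,1-F_c$. By Lemma~\ref{lem:swap}, every decreasing edge of $\phi$ in direction $i$ has an endpoint at which voter $i$ can swap-manipulate. Assign the edge to that endpoint. Then $d\le N$, so $\phi$ differs from an increasing Boolean function with probability $O(\delta_{\mathcal Q})$.

This gives the first claim. It also shows that $F_c$ is that close both to an increasing and to a decreasing Boolean function. Those two have nonpositive covariance, so $F_c$ has variance $O(\delta_{\mathcal Q})$ on $\mathcal Q$. Now average over $\mathcal Q$.
\end{proof}

\subsection{General case}

We first dispose of dictators who choose among three or more alternatives. If there is none, we write each $F_a$ approximately as a sum of functions of single comparisons $x^{ab}$, and then round the summands.

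\subsubsection{Isolating the dictatorial voter}

Let $\nu_i(u)$ be the probability that voter $i$ can swap-manipulate given $\sigma_i=u$. Its mean is at most $\Pr[N>0]\le\delta$. Put $\beta=1/(40k^3)$, $X_i=\{u:\nu_i(u)>\beta\}$ and $w_i=\Pr[\sigma_i\in X_i]$.

\begin{lemma}\label{lem:rare}
$\sum_iw_i\lesssim\delta$.
\end{lemma}
\begin{proof}
Let $J$ be a set of voters with $\sum_{i\in J}w_i\le\beta/2$. For $i\in J$, consider the event that $\sigma_i\in X_i$, voter $i$ can swap-manipulate, and $\sigma_j\notin X_j$ for all other $j\in J$. These events are disjoint, and the $i$th has probability at least $w_i\beta/2$. Hence $\sum_{i\in J}w_i\le2\delta/\beta\le\beta/4$. Each $w_i$ is at most $\delta/\beta\le\beta/4$, so we can add voters to $J$ one at a time until $J=[n]$.
\end{proof}

\begin{lemma}\label{lem:options}
For each voter $i$ there is a set $H_i$ of alternatives, depending only on the other voters, such that $f_i=\best_{H_i}(\sigma_i)$ satisfies $\Pr[f\ne f_i]\lesssim\delta$. Moreover, the fraction of rankings $u$ with $\Pr[f\ne f_i\mid\sigma_i=u]>1/20$ is $\lesssim w_i$. (If $H_i=\emptyset$ then $f_i$ elects nobody.)
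\end{lemma}
\begin{proof}
Let $u^a$ denote $u$ with $a$ raised to the top, and let $\Gamma^*(u,v)$ be the union over all $a$ of the paths $\Gamma(u,u^a)$ and $\Gamma(u^a,v^a)$. It contains at most $2k^3$ rankings. For independent uniform $u,v$, every ranking belongs to it with probability $\lesssim1/k!$. Indeed, the first path only moves $a$, and the pair $(u^a,v^a)$ is a uniform pair conditioned on an event of probability $1/k^2$.

Fix $v$ and the other voters, regard $f$ as a function of $\sigma_i$, and let $H_i=\{a:f(v^a)=a\}$. Suppose that voter $i$ cannot swap-manipulate anywhere in $\Gamma^*(u,v)$, and let $b=f(u)$. We apply Lemma~\ref{lem:swap} along the paths. Raising $b$ gives $f(u^b)=b$. The path from $u^b$ to $v^b$ does not move $b$, so $b\in H_i$. If $u$ prefers $a$ to $b$, then raising $a$ does not move $b$, so $f(u^a)=b\ne a$. The path from $u^a$ to $v^a$ does not move $a$, so $a\notin H_i$. Thus $f(u)=\best_{H_i}(u)$.

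Averaging over the other voters,
\[
 \Pr[f\ne f_i\mid\sigma_i=u]\le\sum_{u'\in\Gamma^*(u,v)}\nu_i(u').
\]
For random $u,v$, the right-hand side has mean $\lesssim\delta$. It exceeds $1/20$ only if $\Gamma^*(u,v)$ meets $X_i$, which has probability $\lesssim w_i$. By Markov's inequality, some fixed $v$ satisfies both bounds up to a factor of $3$.
\end{proof}

\begin{lemma}\label{lem:dictator}
Either $\Pr[f\ne\best_H(\sigma_i)]\lesssim\delta$ for some voter $i$ and some fixed $H$ with $|H|\ge3$, or $\Pr[|H_i|\ge3]\le1/20$ for all $i$.
\end{lemma}
\begin{proof}
Fix $i$ and a triple of alternatives, and let $Z$ be the indicator that $H_i$ contains the triple. Let $e$ be any pair. We can name the triple $\{a,b,c\}$ so that $a\notin e$. Define a map to functions of the other voters by
\[
 \Lambda\Phi=\sum_{U\subseteq\{b,c\}}(-1)^{|U|}\E_{\sigma_i}[\Phi\mid\text{the set of alternatives above $a$ in $\sigma_i$ is $U$}].
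\]
Each conditioning event has probability at least $k^{-3}$, so $\Lambda$ has norm $\lesssim1$. On that event, $f_i=a$ if and only if $a\in H_i$ and $H_i\cap U=\emptyset$. Hence $\Lambda1_{f_i=a}=Z$, and Lemmas~\ref{lem:base} and~\ref{lem:options} give $Z\approx_\delta\Lambda E_eF_a$. The right-hand side is invariant under $s_{j,e}$ for all $j\ne i$, and so $Z\approx_\delta E_eZ$.

As $e$ was arbitrary, Lemma~\ref{lem:poincare} gives $\Var[Z]\lesssim\delta$. So for each triple, either the event that it lies in $H_i$ or the complementary event has probability $\lesssim\delta$. If the former holds for all voters and triples, we get the second conclusion.

Otherwise, some $H_i$ contains some $\{a,b,c\}$ except with probability $\lesssim\delta$. For every other alternative $d$, the events $d\in H_i$ and $\{a,b,d\}\subseteq H_i$ then differ with probability $\lesssim\delta$. Hence $H_i$ equals a fixed set $H\supseteq\{a,b,c\}$ except with probability $\lesssim\delta$, which gives the first conclusion.
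\end{proof}

Under the first conclusion, no alternative wins with probability more than $1/2$, and Theorem~\ref{thm:structure} holds. From now on we assume the second.

\subsubsection{Pairwise pieces}

The next lemma can be viewed as a robust form of Gibbard's decomposition of strategyproof randomized rules into one-voter parts and two-alternative parts~\cite{Gib77}.

\begin{lemma}\label{lem:pairs}
There are functions $g_{ab}$ of $x^{ab}$, with $g_{ba}=-g_{ab}$, such that $F_a\approx_\delta\E[F_a]+\sum_{b\ne a}g_{ab}$ for all $a$.
\end{lemma}
\begin{proof}
For $S\ne\emptyset$, put
\[
 \delta_S=\sum_c\sum_{e\not\ni c}\|F_c^S-E_eF_c^S\|^2.
\]
By Lemma~\ref{lem:base}, $\sum_S\delta_S\lesssim\delta$. Let $e=\{a,b\}$. Since $D_{i,e}E_e=0$ and $\sum_cF_c^S=0$, every voter $i$ satisfies
\begin{equation}\label{eq:local}
 D_{i,e}F_c^S\approx_{\delta_S}0\quad(c\notin e),\qquad D_{i,e}F_a^S\approx_{\delta_S}-D_{i,e}F_b^S.
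\end{equation}

Order each pair $e=\{a,b\}$ once and for all, and let $\chi_S^e=\prod_{j\in S}(2x_j^{ab}-1)$. With $i=\min S$, let $m_{S,e}$ be the number minimizing
\[
 \gamma_{S,e}=\|D_{i,e}(F_a^S-m_{S,e}\chi_S^e)\|^2.
\]
Define $g_{ab}=\sum_{S\ne\emptyset}m_{S,e}\chi_S^e$ and $g_{ba}=-g_{ab}$.

For an alternative $c$, consider $\Psi=F_c^S-\sum_{d\ne c}g_{cd}^S$. The operator $D_{i,e}$ annihilates $\chi_S^{e'}$ for $e'\ne e$, so~\eqref{eq:local} shows that $\|D_{i,e}\Psi\|^2\lesssim\delta_S+\gamma_{S,e}$ for every $e$. Since $\Psi$ has mean zero in $\sigma_i$, Lemma~\ref{lem:poincare} for this one voter gives
\begin{equation}\label{eq:component}
 \Bigl\|F_c^S-\sum_{d\ne c}g_{cd}^S\Bigr\|^2\lesssim\delta_S+\sum_e\gamma_{S,e}.
\end{equation}
It remains to prove that $\sum_S\gamma_{S,e}\lesssim\delta$ for each $e=\{a,b\}$.

\emph{Sets of size at least two.} Let $i=\min S$, let $j\in S\setminus\{i\}$, and let $\Phi=D_{i,e}F_a^S$. Every pair $e'\ne e$ omits $a$ or $b$. In the first case $\Phi\approx_{\delta_S}D_{i,e}E_{e'}F_a^S$. In the second, $\Phi\approx_{\delta_S}-D_{i,e}E_{e'}F_b^S$ by~\eqref{eq:local}. Both approximations are invariant under $s_{l,e'}$ for all $l\ne i$.

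Apply Lemma~\ref{lem:poincare} to the voters other than $i$, for each value of $\sigma_i$. It approximates $\Phi$ by its conditional expectation given $\sigma_i$ and $x^{ab}$. This function depends only on the voters in $S$, and has mean zero in each voter of $S\setminus\{i\}$. Arguing in the same way for $j$, we find functions $\psi,\psi'$ of one ranking such that
\[
 D_{i,e}F_a^S\approx_{\delta_S}\psi(\sigma_i)\chi^e_{S\setminus\{i\}},\qquad D_{j,e}F_a^S\approx_{\delta_S}\psi'(\sigma_j)\chi^e_{S\setminus\{j\}}.
\]
Let $\xi=D_e(2x^{ab}-1)$, a function of one ranking with $\|\xi\|^2=2/k$. Applying $D_{j,e}$ to the first relation and $D_{i,e}$ to the second gives $\psi(\sigma_i)\xi(\sigma_j)\approx_{\delta_S}\xi(\sigma_i)\psi'(\sigma_j)$. So the component of $\psi$ orthogonal to $\xi$ has squared norm $\lesssim\delta_S$. Since $D_{i,e}\chi_S^e=\xi(\sigma_i)\chi^e_{S\setminus\{i\}}$, we conclude that $\gamma_{S,e}\lesssim\delta_S$.

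\emph{Singletons.} The preceding case holds for all pairs, so~\eqref{eq:component} gives
\begin{equation}\label{eq:partial}
 F_a=\E[F_a]+\sum_iF_a^{\{i\}}+\sum_{d\ne a}\sum_{|S|\ge2}g_{ad}^S+R,\qquad\|R\|^2\lesssim\delta.
\end{equation}
For a ranking $u$ with $a$ immediately above $b$, let
\[
 \alpha_i(u)=\Pr[f=a\mid\sigma_i=u]-\Pr[f=a\mid\sigma_i=s_eu].
\]
Below, $u,u'$ are independent and uniform among such rankings. The function $D_{i,e}F_a^{\{i\}}$ equals $\alpha_i(u)/2$ at $u$ and $-\alpha_i(u)/2$ at $s_eu$, and vanishes when $a,b$ are not adjacent. Hence $\gamma_{\{i\},e}\le\Var[\alpha_i(u)]$.

Take a random profile, and let $I$ be the set of voters who rank $a,b$ adjacently. Form a second profile by redrawing the ranking of each voter in $I$, subject to $a,b$ being adjacent. It too is uniform. Identify the $e$-cubes of both profiles with $\{0,1\}^I$, and let $u_i,u'_i$ be the rankings of voter $i\in I$ in the two cubes when $x_i=1$.

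Subtract the two restrictions of~\eqref{eq:partial}. The terms $g_{ab}^S$ cancel, and the terms $g_{ad}^S$ with $d\ne b$ are constant on each cube. So a $\{0,\pm1\}$-valued function equals
\[
 \text{constant}+\sum_{i\in I}(\alpha_i(u_i)-\alpha_i(u'_i))x_i
\]
plus the difference of the two restrictions of $R$. Apply Lemma~\ref{lem:fkn} and average, recalling that $\Pr[i\in I]=2/k$:
\begin{equation}\label{eq:integers}
 \sum_i\E[\dist(\alpha_i(u)-\alpha_i(u'),\Z)^2]\lesssim\delta.
\end{equation}

Finally, we show that the nearest integer is almost always $0$. If $|H|\le2$ then $1_{\best_H(u)=a}-1_{\best_H(s_eu)=a}=1_{H=e}$. By Lemma~\ref{lem:options} and the bound $\Pr[|H_i|\ge3]\le1/20$, it follows that $|\alpha_i(u)-\Pr[H_i=e]|\le3/20$ except with probability $\lesssim w_i$. Thus $|\alpha_i(u)-\alpha_i(u')|$, which is always at most $2$, exceeds $1/2$ with probability $\lesssim w_i$. Combining this with~\eqref{eq:integers} and Lemma~\ref{lem:rare},
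\[
 \sum_i\gamma_{\{i\},e}\le\sum_i\E[(\alpha_i(u)-\alpha_i(u'))^2]\lesssim\delta+\sum_iw_i\lesssim\delta.\qedhere
\]
\end{proof}

\subsubsection{Rounding the pieces}

\begin{lemma}\label{lem:round}
There are increasing integer-valued functions $G_{ab}$ of $x^{ab}$, with median zero and $G_{ba}=-G_{ab}$, and integers $z_a$, such that $F_a\approx_\delta z_a+\sum_{b\ne a}G_{ab}$ for all $a$.
\end{lemma}
\begin{proof}
Fix $e=\{a,b\}$, write $g=g_{ab}$, and let $R=F_a-\E[F_a]-\sum_{d\ne a}g_{ad}$, so that $\|R\|^2\lesssim\delta$. On each $e$-cube, $g$ equals $F_a-R$ up to an additive constant.

By Lemma~\ref{lem:base}, this implies $\E[d_I(g)^2]\lesssim\delta$ when $I$ contains each voter with probability $2/k$. Since $d_I(g)$ increases with $I$, the same holds for probability $1/k$. Split the voters at random into $k$ classes and apply Lemma~\ref{lem:glue}. We obtain an increasing function $g'$ of $x^{ab}$ with $g'\approx_\delta g$.

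Next, let $W=\exp(2\pi\sqrt{-1}\,g)$. Let $x,x'$ be the values of $x^{ab}$ at two independent points in the $e$-cube of a random profile. Since $F_a$ is integer-valued, $\E|W(x)-W(x')|^2=O(\|R\|^2)$. On the other hand, $x'$ is obtained from $x$ by resampling each coordinate with probability $2/k$, so
\[
 \E|W(x)-W(x')|^2=2\sum_S\bigl(1-(1-2/k)^{|S|}\bigr)\|W^S\|^2\ge\frac4k\Var[W].
\]
Hence $\Var[W]\lesssim\delta$, and so $\E[\dist(g(x)-g(y),\Z)^2]\lesssim\delta$ for independent $x,y$. Fixing $y$, we get a constant $\theta$ with $\E[\dist(g-\theta,\Z)^2]\lesssim\delta$.

Let $G_{ab}$ be $\lfloor g'-\theta+1/2\rfloor$ minus an integer median of this function, and let $G_{ba}=-G_{ab}$, which is increasing in $x^{ba}$. Then $\Var[g_{ab}-G_{ab}]\lesssim\delta$. Doing this for all pairs, each function $F_a-\sum_bG_{ab}$ is integer-valued with variance $\lesssim\delta$. Take $z_a$ to be an integer nearest to its mean.
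\end{proof}

\subsubsection{Completing the proof}

For distinct $c,d$, we can apply Lemma~\ref{lem:two} to $F_c$, with $g=G_{cd}$ and with $h$ equal to $\sum_{d'\ne c,d}G_{cd'}$ minus an integer median. Both functions are $c$-increasing, and the error is $\lesssim\delta$.

Suppose that every alternative wins with probability at most $4/5$, and let $a$ be the most likely winner. Then $\Var[F_a]\ge1/(5k)$, so $\Var[G_{ab}]\gtrsim1$ for some $b$. Applying Lemma~\ref{lem:two} with $(c,d)=(a,b)$ and with $(c,d)=(b,a)$ gives
\[
 \Var[F_a-G_{ab}]\lesssim\delta,\qquad\Var[F_b+G_{ab}]\lesssim\delta.
\]
The Boolean function $F_a+F_b$ therefore has variance $\lesssim\delta$. Its mean is at least $1/k$, so $\Pr[f\notin\{a,b\}]\lesssim\delta$. Moreover, $F_a\approx_\delta z+G_{ab}$ for some integer $z$. The duel that elects $a$ when $z+G_{ab}\ge1$ and $b$ otherwise differs from $f$ with probability $\lesssim\delta$. This proves (a).

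Suppose instead that $a$ wins with probability more than $4/5$. If $c,d\ne a$ are distinct, then $\E[F_c],\E[F_d]\le1/5$, and Lemma~\ref{lem:two} bounds the negative parts of both $G_{cd}$ and $G_{dc}=-G_{cd}$. Hence $G_{cd}\approx_\delta0$, and so $F_c\approx_\delta z_c+G_{ca}$. Taking $A_c$ to be the indicator of $z_c+G_{ca}\ge1$ proves (b), and with it Theorem~\ref{thm:structure}.

\section{Random misreports and tightness}

In this section we derive the bound on manipulation power. We then construct the rules that show that all our bounds are tight.

\subsection{Manipulation power}

\begin{lemma}\label{lem:power}
Every rule satisfies $\E[N]\le2k^2\sum_iM_i(f)$.
\end{lemma}
\begin{proof}
Fixing the other voters, it suffices to treat a single voter. Let $p_c=\Pr[f=c]$, and let $q_c$ be the probability that the voter prefers $c$ to the winner. Then $M_1(f)=\sum_cp_cq_c$.

Let $H=\{c:p_c\ge1/(2k)\}$. An alternative $c\notin H$ is ranked first with probability $1/k$, so $q_c\ge1/(2k)$. Therefore
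\[
 \Pr[f\ne\best_H]\le\sum_{c\notin H}p_c+\sum_{c\in H}q_c\le2kM_1(f).
\]
If the voter can swap-manipulate at $u$, then $f$ differs from the nonmanipulable rule $\best_H$ at $u$ or at one of its $k-1$ neighbours. This has probability at most $2k^2M_1(f)$.
\end{proof}

Together with Theorem~\ref{thm:main}, the lemma gives the following.

\begin{corollary}\label{cor:power}
For $0<\epsilon\le1/2$, every $\epsilon$-far rule satisfies $\sum_iM_i(f)\ge k^{-O(1)}\epsilon^2\log(1/\epsilon)$.
\end{corollary}

\subsection{Extremal rules}

\begin{proof}[Proof of the converse in Theorem~\ref{thm:main}]
Take two disjoint groups of $m$ voters each, a threshold $T$, and three alternatives $a,b,c$. Let $B_1$ be the event that at least $T$ voters of the first group prefer $b$ to $a$, and let $B_2$ be the event that at least $T$ voters of the second group prefer $c$ to $a$. Elect $b$ on $B_1$, elect $c$ on $B_2\setminus B_1$, and elect $a$ otherwise.

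Let $X\sim\mathrm{Bin}(m,1/2)$ and $y=\Pr[X\ge T]$. We will choose $m,T$ so that $2\epsilon\le y\le6\epsilon$. The alternatives $a,b,c$ win with probabilities $(1-y)^2$, $y$ and $y(1-y)$, all at least $\epsilon$. A rule with at most two possible winners omits one of them, and a dictator with $|H|\ge3$ elects $a$ with probability at most $1/3$. So the rule is $\epsilon$-far.

With the other voters fixed, a member of the second group faces a constant or a duel. So does a member of the first group when $B_2$ fails. Thus a voter can manipulate only if $B_2$ holds and she is pivotal for $B_1$.

For the expected number of manipulating voters, take $m=T=\lfloor\log_2(1/\epsilon)\rfloor-1$. Then $y=2^{-m}\in[2\epsilon,4\epsilon]$, and the expectation is at most $m2^{1-m}y=O(\epsilon^2\log(1/\epsilon))$.

For the probability of manipulation, take $m=\lfloor n/2\rfloor$, and let $T$ be maximal subject to $y\ge2\epsilon$. Hoeffding's inequality gives $m/2\le T\le m/2+\sqrt{m\log(1/\epsilon)}$. Put $w=\lceil\sqrt{m/\log(1/\epsilon)}\rceil$. If $C$ is large enough, then for $T-1\le j\le T+w$,
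\[
 \frac{\Pr[X=j+1]}{\Pr[X=j]}=\frac{m-j}{j+1}\ge\max\bigl(\tfrac12,\,1-O(1/w)\bigr).
\]
This implies $y\le3\Pr[X\ge T+1]\le6\epsilon$ and $\Pr[X\in\{T-1,T\}]=O(y/w)$. The rule is therefore manipulable with probability at most
\[
 y\Pr[X\in\{T-1,T\}]=O\Bigl(\epsilon^2\sqrt{\log(1/\epsilon)/n}\Bigr).\qedhere
\]
\end{proof}

Since $M_i(f)$ is at most the probability that voter $i$ can manipulate, the first of these two rules also shows that Corollary~\ref{cor:power} is tight up to the power of $k$.

\end{document}
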